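\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Pro}{Proposition}
\newtheorem{Lem}[Pro]{Lemma}
\newtheorem{theorem}[Pro]{Theorem}
\newtheorem{Cor}[Pro]{Corollary}
\newtheorem*{Pb}{Problem}
\theoremstyle{definition}
\newtheorem{Def}[Pro]{Definition}
\theoremstyle{remark}
\newtheorem{Conv}[Pro]{Convention}
\newtheorem{Rem}[Pro]{Remark}
\def\k{{\mathbf k}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\G{{\mathbb G}}
\def\SL{{\mathrm{SL}}}
\def\bA{{\mathbf A}}
\def\bB{{\mathbf B}}
\let\ot\otimes
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Syz}{Syz}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}

\title{Degree Bounds for Invariants\\ in Positive and Mixed Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

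\begin{abstract}
Hilbert's finiteness theorem for a Chevalley group holds over any Noetherian ring. We determine how large the degrees of the generators can be. We prove an upper bound, over any field and over the integers, which is doubly exponential in the dimension of the representation. We then show that doubly exponential degrees do occur, in every positive characteristic, for every Chevalley group other than a torus, and with bounded weights. They also occur over the integers, and for a fixed finite group scheme. Thus Derksen's polynomial bound does not extend to positive characteristic, and Symonds' bound for finite groups does not extend to finite group schemes. In contrast, closed orbits are separated in polynomial degree over an arbitrary base.

\medskip\noindent
2020 Mathematics Subject Classification: 13A50; 14L24; 20G05; 13D02.

\noindent
Keywords and Phrases: Chevalley group; degree bound; power reductivity; syzygies.
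\end{abstract}

\section{Introduction}
In characteristic zero, finite generation of invariants comes with a good estimate:

\begin{theorem}[Derksen \cite{D}]\label{Derksen}
Let $G$ be a Chevalley group scheme over a field of characteristic zero. There is a constant $c$ such that, for every $n$-dimensional $G$-module $V$ with weights of length at most $h$, where $h\ge2$, the algebra $S(V)^G$ is generated in degrees at most $(nh)^c$.
\end{theorem}

Here a Chevalley group scheme is obtained by base change from a connected split reductive group over $\Z$. Lengths refer to a fixed inner product on the weights, invariant under the Weyl group, and $S(V)$ is the symmetric algebra.

The search for such estimates starts with Hilbert \cite{Hi}, and the first general one is due to Popov \cite{P}. Both Popov and Derksen rely on the Reynolds operator and on the Cohen--Macaulay property of the invariants. In characteristic $p$ and over $\Z$ these are lost. Finite generation survives, by the work of Nagata, Haboush \cite{Ha} and Seshadri \cite{Se}, and Franjou and van der Kallen \cite{FvdK} obtain it over every Noetherian ring from power reductivity. None of these proofs bounds the degrees.

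In characteristic $p$, Kemper \cite{Ke} gives an algorithm that finds generators, and Derksen and Makam \cite{DM1} obtain bounds when $p$ is large with respect to the representation. We know of no earlier bound for all representations of a semisimple group. For a finite group $\Gamma$ the modular problem is solved: building on \cite{KS}, Symonds \cite{Sy} proved the bound $n(|\Gamma|-1)$ for $n,|\Gamma|\ge2$. Linear growth in $n$ is unavoidable by Richman's work \cite{R}. Exponential lower bounds are known when the group grows with the representation \cite{DM2}. For a fixed group, the theorems of Derksen and Symonds would lead one to expect a polynomial bound in every characteristic. We show that the true growth is doubly exponential.

\begin{Def}
A $G$-module is \emph{$h$-bounded} if its weights have length at most $h$. We always take $h\ge2$. Let $\beta(G,V)$ be the least $d$ such that $S(V)^G$ is generated in degrees at most $d$. For a Chevalley group scheme $G$ over a ring $\k$, let $\beta_\k(G;n,h)$ be the supremum of $\beta(G,V)$ over the $h$-bounded $G$-modules $V$ that are free of rank $n$ over $\k$.
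\end{Def}

\begin{theorem}[Upper bound]\label{upper}
Let $G$ be a Chevalley group scheme. There is a constant $c$, independent of the base, such that
\[
\beta_\k(G;n,h)\le h^{2^{cn}}\ \text{ for every field }\k,
\]
\[
\beta_\k(G;n,h)\le h^{2^{cn\log 2n}}\ \text{ for every Dedekind domain }\k .
\]
\end{theorem}

\begin{theorem}[Lower bound]\label{lower}\leavevmode
\begin{enumerate}
\item Let $G$ be a Chevalley group scheme, not a torus, over a field $\k$ of characteristic $p>0$. There are $h$ and $\epsilon>0$, depending only on $G$ and $p$, such that for all large $n$
\[
\beta_\k(G;n,h)\ge
\begin{cases}
2^{2^{\epsilon n}}&\text{if $\k$ is infinite,}\\
2^{2^{\epsilon n/\log n}}&\text{if $\k$ is finite.}
\end{cases}
\]
The same modules give the same lower bounds for the invariants of every sufficiently high Frobenius kernel of $G$.
\item Let $G=(\SL_2)^8$ over $\Z$. There are $h$ and $\epsilon>0$ such that for all large $n$
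\[
\beta_\Z(G;n,h)\ge 2^{2^{\epsilon n/\log n}}.
\]
\end{enumerate}
\end{theorem}

So, over an infinite field of positive characteristic, for $G$ not a torus and for fixed large $h$,
\[
\log\log\beta_\k(G;n,h)\asymp n .
\]
This applies already to $\SL_2$. In characteristic zero, $\beta_\k(G;n,h)$ is bounded as a function of $n$, by Weyl's polarization theorem. Over $\Z$ and over finite fields, our two estimates for $\log\log\beta$ differ by logarithmic factors.

The large generators are not needed to tell orbits apart. Write $V^\#$ for the dual of $V$.

\begin{theorem}[Separation]\label{sep}
Let $G$ be a Chevalley group scheme. There is a constant $c$ with the following property. Let $\k$ be any commutative ring, let $V$ be an $h$-bounded $G$-module, free of finite rank over $\k$, and let $\k\to\Omega$ be a homomorphism to an algebraically closed field. If $x,y\in V^\#\ot\Omega$ have disjoint orbit closures, then $f(x)\ne f(y)$ for some homogeneous $f\in S(V)^G$ of degree at most $h^c$.
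\end{theorem}

Section \ref{sep:section} deduces Theorem \ref{sep} from a quantitative form of the argument of \cite{FvdK}. Theorem \ref{upper} is proved in Section \ref{upper:section}. Its main step uses the Brian\c con--Skoda theorem to place the invariants in an explicit finite module. Sections \ref{matrix:section} and \ref{lower:section} prove Theorem \ref{lower} and can be read independently. There we map a module of covariants onto the syzygies of the ideals of Mayr and Meyer \cite{MM}. Ideals of this kind also underlie the counterexamples of McCullough and Peeva \cite{MP} to the Eisenbud--Goto conjecture, by a different construction.

\section{Power reductivity and separation}\label{sep:section}

\begin{Conv}
Group schemes are flat, affine and of finite type, and modules are rational. Taking invariants commutes with flat base change. In this section $G$ is a Chevalley group scheme with split maximal torus $T$. The letter $c$ denotes a constant which depends only on $G_\Z$ and the inner product, and which may change from one occurrence to the next. As $h\ge2$, constant factors can be absorbed in $h^c$.
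\end{Conv}

\subsection{The exponent in Mumford's conjecture}
We first keep track of the exponent in \cite[Section 3]{FvdK}. The separate treatment of large primes is suggested by a comment in the source file of that paper.

\begin{Pro}\label{Mumford}
Let $\k$ be a local ring. Let $\varphi:M\to L$ be a surjection from an $h$-bounded $G$-module onto a cyclic $\k$-module with trivial action. Then $(S^dM)^G\to S^dL$ is onto for some $d$ with $1\le d\le h^c$.
\end{Pro}

\begin{proof}
Replacing $M$ by its invariants under the centre, we may take $G$ semisimple and simply connected \cite[3.5]{FvdK}. Let $p$ be the residue characteristic and $\rho$ the half sum of the positive roots. Choose a constant $a$ such that
\[
|\langle\mu,\alpha^\vee\rangle|+\langle\rho,\alpha^\vee\rangle\le ah
\]
for all positive roots $\alpha$ and all weights $\mu$ of length at most $2h$.

Suppose $0<p\le ah$. Take $r$ minimal with $p^r>ah$, so that $p^r\le(ah)^2$. Then $(p^r-1)\rho+\mu$ is dominant for all $\mu$ as above. Under this condition, \cite[3.2 and Proposition 14]{FvdK} show that one may take for $d$ the rank of the $r$-th Steinberg module. This rank is $p^{rN}$, where $N$ is the number of positive roots.

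Suppose $p=0$ or $p>ah$. We claim that every $h$-bounded module $M'$ is acyclic; taking $M'=\ker\varphi$ then gives $d=1$. For dominant $\mu$ of length at most $h$, the Weyl module $\Delta_\mu$ and the costandard module $\nabla_\mu$ agree over $\Z_{(p)}$ by \cite[II.5.6]{J}. So $\Delta_\mu\ot_\Z Y$ is acyclic for every $\k$-module $Y$ with trivial action, by Kempf vanishing and universal coefficients. Order the weights of length at most $h$ totally, refining dominance, and let $\mu$ be the highest weight of $M'$. The natural map $\Delta_\mu\ot_\Z M'_\mu\to M'$ of \cite[4.2]{FvdK} has $h$-bounded kernel and cokernel, with lower weights. They are acyclic by induction, hence so is $M'$.
\end{proof}

\subsection{Separating orbit closures}
We use Koll\'ar's Nullstellensatz \cite{Ko} in the following form. If $Y_1,Y_2$ are disjoint irreducible closed subvarieties of affine $m$-space over an algebraically closed field, then some polynomial of degree at most $(m+1)\deg Y_1\deg Y_2$ equals $1$ on $Y_1$ and $0$ on $Y_2$.

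\begin{proof}[Proof of Theorem \ref{sep}]
Choose a polynomial ring over $\k$ that maps onto $\Omega$, and localize it at the kernel. This is a flat base change, so we may assume that $\k$ is local with residue field $\Omega$.

Let $O_x,O_y$ be the orbit closures. A root subgroup acts on $V^\#$ by polynomials of degree $O(h)$, and $T$ acts by monomials with exponents $O(h)$. So, on the big cell of $G$, an orbit map is given by Laurent polynomials in $\dim G$ variables with exponents $O(h)$. It follows that $O_x$ and $O_y$ span a vector space of dimension at most $h^c$. By B\'ezout's theorem they have degree at most $h^c$; compare \cite{D}. Apply Koll\'ar's theorem in their span and extend the resulting polynomial. We get an element of $S(V)\ot\Omega$, of degree at most $e\le h^c$, which is $1$ on $O_x$ and $0$ on $O_y$.

Let $M$ consist of the elements of $S(V)$ of degree at most $e$ that vanish on $O_y$ and are constant on $O_x$. This is an $eh$-bounded $G$-module, and evaluation at $x$ maps it onto the trivial cyclic module $\Omega$. Apply Proposition \ref{Mumford} and then the multiplication $S^dM\to S(V)$. We find an invariant of degree at most $de\le h^c$ with value $1$ at $x$ and $0$ at $y$. One of its homogeneous components separates $x$ from $y$.
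\end{proof}

\subsection{Consequences}
Over an algebraically closed field the quotient map $V^\#\to\Spec S(V)^G$ is onto, and two points have the same image if and only if their orbit closures meet. A point is \emph{semistable} if its orbit closure does not contain $0$. If a set of homogeneous invariants of positive degree has no common semistable zero, then $S(V)^G$ is finite over the subalgebra it generates, by the graded Nakayama lemma.

\begin{Cor}
Let $\k$ be an algebraically closed field of characteristic $p>0$, and let $V$ be finite dimensional and $h$-bounded. Every element of $S(V)^G$ has a $p^r$-th power, for some $r$, in the subalgebra generated in degrees at most $h^c$.
\end{Cor}

\begin{proof}
By Theorem \ref{sep}, the inclusion of this subalgebra is finite and induces a bijection on $\k$-points. Now apply the proposition in \cite[4.4]{FvdK}.
\end{proof}

For the upper bound we need parameters which all have the same degree.

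\begin{Lem}\label{parameters}
Let $\k$ be a field or a discrete valuation ring, with infinite residue field $\kappa$. Let $V$ be $h$-bounded and free of rank $n$. There are algebraically independent invariants $f_1,\dots,f_s$, with $s\le n$, homogeneous of the same degree $\sigma\le h^{c2^n}$, such that $S(V)^G$ is finite over $\k[f_1,\dots,f_s]$.
\end{Lem}

\begin{proof}
Put $R=S(V)^G$, and let $\Omega$ be an algebraic closure of $\kappa$. Let $e\le h^c$ be an integer bounding the degrees in Theorem \ref{sep}. Let $q$ be the largest power of the characteristic exponent of $\kappa$ with $q\le e$.

Consider the sets $\Xi$ of weights of $V^\#$ that are minimal among those with $0$ in their convex hull. There are at most $2^n$ of them. By Cramer's rule each has a relation $\sum_{\mu\in\Xi}a_\mu\mu=0$ with positive integers $a_\mu$ whose sum $e_\Xi$ is at most $h^c$. Put
\[
\sigma=q\,e^2\prod_\Xi e_\Xi .
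\]

We claim that $R_\sigma$ does not vanish at any semistable $x\in V^\#\ot\Omega$. We may assume that the orbit of $x$ is closed. Let $\mathcal D$ be the set of $d\in\{1,\dots,e\}$ such that $R_d$ does not vanish at $x$. It is not empty, by Theorem \ref{sep} with $y=0$. Write $\gcd\mathcal D=q'm$, where $q'$ divides $q$ and $m$ is invertible in $\kappa$. Let $\zeta$ be a primitive $m$-th root of unity. Invariants of degree at most $e$ do not separate the closed orbits of $x$ and $\zeta x$. So $gx=\zeta x$ for some $g\in G(\Omega)$.

Replace $g$ by its semisimple part. After moving $x$ in its orbit we may assume $g\in T(\Omega)$. Then $\mu(g)=\zeta$ for every weight $\mu$ occurring in $x$. As $x$ is semistable, these weights include one of the sets $\Xi$. Hence $\zeta^{e_\Xi}=1$, and $\gcd\mathcal D$ divides $\sigma$. A multiple of $\gcd\mathcal D$ that is at least $e^2$ is a sum of elements of $\mathcal D$. A suitable product of invariants now proves the claim.

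The $\k$-module $S(V)/R$ embeds in $S(V)\ot\k[G]$, so it is torsion free. Thus $R\ot\kappa$ is a subalgebra of $S(V\ot\kappa)^G$. By the claim, both are finite over the algebra generated by $R_\sigma\ot\kappa$. Noether normalization gives $f_1,\dots,f_s\in R_\sigma$ whose reductions are algebraically independent and generate an algebra over which $R\ot\kappa$ is finite. Then the $f_i$ are algebraically independent over $\k$. Nakayama's lemma, applied in each degree, shows that $R$ is finite over $\k[f_1,\dots,f_s]$.
\end{proof}

\section{The upper bound over a Dedekind base}\label{upper:section}
In this section we pass from parameters to generators. Reductivity plays no further part.

\begin{Pro}\label{generators}
Let $\k$ be a field or a discrete valuation ring. Let $G$ be a group scheme over $\k$ and $V$ a $G$-module, free of rank $n$. Suppose that $S(V)^G$ is integral over $P=\k[f_1,\dots,f_s]$, where the $f_i$ are algebraically independent homogeneous invariants of degree $\sigma$. Then, with an absolute constant $C$,
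\[
\beta(G,V)\le
\begin{cases}
(2n\sigma)^{2^{Cn}}&\text{if $\k$ is a field,}\\
(2n\sigma)^{2^{Cn\log2n}}&\text{otherwise.}
\end{cases}
\]
\end{Pro}

Write $S=S(V)=\k[x_1,\dots,x_n]$. We have $s\le n$. We may assume $s\ge1$, as otherwise $S^G=\k$.

\subsection{A finite module containing the invariants}
Recall the Brian\c con--Skoda theorem of Lipman and Sathaye \cite{LS}. If an ideal $I$ of a regular Noetherian domain has $s$ generators, then for $j\ge s$ the integral closure of $I^j$ lies in $I^{j-s+1}$.

\begin{Lem}\label{Skoda}
The algebra $S^G$ is contained in the $P$-submodule of $S$ generated by the monomials of degree less than $n\sigma$.
\end{Lem}

\begin{proof}
Let $I=(f_1,\dots,f_s)S$. Take a homogeneous invariant $f$ of degree $e\ge s\sigma$, and put $j=\lfloor e/\sigma\rfloor$. There is an equation $f^m+a_1f^{m-1}+\dots+a_m=0$ in which $a_i\in P$ is homogeneous of degree $ie$ in $S$. Then $a_i\in I^{ij}$. So $f$ is integral over $I^j$, and therefore lies in $I^{j-s+1}$. It is thus a combination of monomials in the $f_i$, with coefficients in $S$ of degree $e-(j-s+1)\sigma<s\sigma$.
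\end{proof}

\subsection{Reduction to linear equations}
We now proceed as one does for finite groups in the modular case \cite[Chapter 3]{DK}, with an extra elimination because $S$ is not finite over $P$. We need the following bounds for a system of $m$ linear equations over a polynomial ring in $N$ variables, all of whose data have degree at most $d$, where $d\ge1$.
\begin{itemize}
\item[(H1)] Over a field, a solvable system has a solution of degree at most $(2md)^{2^N}$.
\item[(H2)] Over a field, the solutions of a system with zero right-hand side are generated in degrees at most $(2md)^{2^N}$.
\item[(A)] Over a discrete valuation ring, (H2) holds with the bound $(2md)^{2^{O(N\log2N)}}$, the implied constant being absolute.
\end{itemize}
The first two go back to Hermann \cite{He}; see \cite[Section 3]{As}. The third is due to Aschenbrenner \cite[Section 4]{As}.

\begin{proof}[Proof of Proposition \ref{generators}]
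Let $g_1,\dots,g_t$ be the monomials of degree less than $n\sigma$, so that $t\le(n\sigma)^n$. By Lemma \ref{Skoda}, $S^G$ is the image of the $P$-module
\[
\mathcal K=\Big\{a\in P^t\ \Big|\ \sum_j a_jg_j\in S^G\Big\}.
\]
The $g_j$ span a $G$-module. Its matrix coefficients span a free $\k$-submodule of $\k[G]$, of rank at most $t^2$ and containing $1$. The coaction $\Delta:S\to S\ot\k[G]$ is $P$-linear. Expanding the $\Delta g_j-g_j\ot1$ in a basis of that submodule, we see that $\mathcal K$ is defined by at most $t^2$ equations
\begin{equation}\label{eqs}
\sum_j a_jg_{lj}=0\ \text{ in }S,\qquad\text{where }\deg g_{lj}<n\sigma .
\end{equation}

Identify $P$ with a polynomial ring $\k[z_1,\dots,z_s]$, and let $F$ be its fraction field. The domain $S$ embeds in
\[
S\ot_PF=F[x_1,\dots,x_n]/(f_1-z_1,\dots,f_s-z_s).
\]
Put $e=(2n\sigma)^{2^n}$. By (H1) over the field $F$, the equations \eqref{eqs} hold if and only if there are $b_{li}\in F[x_1,\dots,x_n]$, of degree at most $e$, with
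\[
\sum_j a_jg_{lj}=\sum_i b_{li}(f_i-z_i)\qquad\text{for all }l.
\]
Compare coefficients of the monomials in $x$. The condition becomes solvability of $\mathsf Aa=\mathsf Bb$ for a vector $b$ over $F$. Here $\mathsf A$ has entries in $\k$, and $\mathsf B$ has entries in $P$ of degree at most one in $z$. Both have at most $m=t^2(e+\sigma+1)^n$ rows.

By Cramer's rule, the left kernel of $\mathsf B$ over $F$ has a basis whose nonzero entries are, up to sign, minors of $\mathsf B$. Let $\mathsf C$ be the matrix with these rows. Then
\[
\mathcal K=\{a\in P^t\mid \mathsf C\mathsf Aa=0\}.
\]
This is a system of at most $m$ equations, of degree at most $m$, in at most $n$ variables $z_i$. Since $m\le(2n\sigma)^{2^{O(n)}}$, (H2) or (A) shows that $\mathcal K$ is generated in $z$-degrees at most some $d$ of the size stated in the proposition. So $S^G$ is generated by the $f_i$ and by invariants of degree at most $\sigma d+n\sigma$.
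\end{proof}

\subsection{Reduction to local rings}
\begin{proof}[Proof of Theorem \ref{upper}]
Generation in degrees at most $d$ can be tested after localizing at the maximal ideals of $\k$, and after a faithfully flat extension. So we may assume that $\k$ is a field or a discrete valuation ring, with maximal ideal $\mathfrak m$. Replacing it by $\k[u]_{\mathfrak m\k[u]}$ makes the residue field infinite. Now combine Lemma \ref{parameters} and Proposition \ref{generators}.
\end{proof}

\section{Linear matrices and systems of subspaces}\label{matrix:section}
No group appears in this section. From now on $\k$ is a field or $\Z$. We let $\kappa$ be $\k$ in the first case and a finite prime field in the second. A bar denotes base change to $\kappa$.

\subsection{The examples of Mayr and Meyer}
We use the examples of \cite{MM} in the form given to them by Bayer and Stillman \cite{BS}; see also \cite[Section 3]{BM}.

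\begin{theorem}[Mayr--Meyer, Bayer--Stillman]\label{MayrMeyer}
There is a constant $C$ with the following property. For every $m\ge1$ there are at most $Cm$ polynomials $g_j$ in at most $Cm$ variables, each a monomial or a difference of two monomials, of degrees between $1$ and $C$, whose module of syzygies over any field is not generated by vectors with entries of degree less than $2^{2^m}$.
\end{theorem}

\begin{Lem}\label{matrix}
For every $m\ge1$ there are free $\k$-modules $X$ and $B_0$ of rank $O(m)$, and $r=O(m)$ linear maps $X\to B_0$ of the form
\[
c_j(x)=\ell_j(x)b_j+\ell'_j(x)b'_j,\qquad \ell_j,\ell'_j\in X^\#,\quad b_j,b'_j\in B_0,
\]
with the following properties. Put
\[
\Syz_\k=\Big\{a\in\k[X]^r\ \Big|\ \sum_ja_j(x)c_j(x)=0\Big\},
\]
and define $\Syz_\kappa$ in the same way over $\kappa$. Then $\Syz_\k\to\Syz_\kappa$ is onto, and $\Syz_\kappa$ is not generated by vectors with entries of degree less than $2^{2^m}$.
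\end{Lem}

\begin{proof}
The coordinates on $X$ are the variables of Theorem \ref{MayrMeyer} and one more variable $z$. Let $\mathcal M$ be the set of monomials that divide a monomial of some $g_j$. It has $O(m)$ elements. Let $B_0$ have basis $(v_\mu)_{\mu\in\mathcal M}$. For $\mu\ne1$ in $\mathcal M$, choose a variable $x_\mu$ dividing $\mu$ and put $[\mu]=x_\mu v_{\mu/x_\mu}$. We take columns $c_j$ of two kinds:
\begin{itemize}
\item $[\mu]-zv_\mu$, for each $\mu\ne1$ in $\mathcal M$;
\item $[\mu]-[\mu']$ or $[\mu]$, for each of the given polynomials $\mu-\mu'$ or $\mu$.
\end{itemize}
The module $\k[X]\ot B_0$ has a $\k$-basis of monomial multiples of the $v_\mu$. Passing to the cokernel of our matrix only identifies or kills basis elements. So this cokernel is free over $\k$, and the formation of the kernel commutes with base change.

Now work over $\kappa$ and set $z=1$. The columns of the first kind then generate the kernel of the module map $v_\mu\mapsto\mu$. Hence every syzygy of the $g_j$ extends to an element of the kernel of the specialized matrix. Homogenizing the entries of that element to a common degree gives an element of $\Syz_\kappa$. So generators of $\Syz_\kappa$ yield, by specialization and projection, generators of the syzygies of the $g_j$, with no increase of degree.
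\end{proof}

\subsection{Seven subspaces}
A \emph{system} $\bA=(A;A_1,\dots,A_7)$ is a free module $A$ of finite rank with seven direct summands. A morphism $\bA\to\bB$ is a linear map $A\to B$ that sends each $A_i$ into $B_i$. Encoding operators by their graphs in such a system is a standard device; compare Brenner \cite{Br}.

\begin{Lem}\label{systems}
Keep the data of Lemma \ref{matrix}. There are systems $\bA,\bB$ over $\k$ with $B_0\subseteq B$, a linear map $\iota:X\to A$, morphisms $\phi_1,\dots,\phi_r:\bA\to\bB$, and linear forms $\varepsilon_1,\dots,\varepsilon_r$ on $\Hom(\bar\bA,\bar\bB)$, such that
\[
\phi_j\iota=c_j,\qquad \varepsilon_j(\bar\phi_i)=\delta_{ij},\qquad
\psi\bar\iota=\sum_j\varepsilon_j(\psi)\bar c_j\quad\text{for all }\psi\in\Hom(\bar\bA,\bar\bB).
\]
The ranks of $A$ and $B$ are $O(m)$ if $\kappa$ is infinite, and $O(m\log2m)$ in general.
\end{Lem}

\begin{proof}
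Choose nonconstant monic polynomials $\chi_1,\dots,\chi_r\in\k[t]$ that are pairwise coprime over $\kappa$. They can be taken linear if $\kappa$ is infinite, and of degree $O(\log2r)$ in any case. Put $D_j=\k[t]/(\chi_j)$ and $D=\bigoplus_jD_j$. Let $e_j$ be the element $1$ of $D_j$. Choose $\lambda_j\in D^\#$ with $\lambda_j(e_j)=1$ and $\lambda_j(D_i)=0$ for $i\ne j$.

Let $A=D^4$. With $u,v,w$ running through $D$, put
\begin{gather*}
A_1=\{(u,v,0,0)\},\quad A_2=\{(0,0,w,0)\},\quad A_3=\{(0,0,0,w)\},\\
A_4=\{(0,0,w,w)\},\quad A_5=\{(0,0,w,tw)\},\\
A_6=\{(w,0,w,0)\},\quad A_7=\{(0,w,w,0)\}.
\end{gather*}
Let $B=B_0\oplus D\oplus D$, and define $\Pi:A\to B$ by
\[
\Pi(u,v,w,w')=\Big(\sum_j\big(\lambda_j(u)b_j+\lambda_j(v)b'_j\big),\,w,\,w'\Big).
\]
Put $B_1=B_0$ and $B_i=\Pi(A_i)$ for $i\ge2$. These are direct summands. Finally, put
\[
\iota(x)=\Big(\sum_j\ell_j(x)e_j,\ \sum_j\ell'_j(x)e_j,\ 0,\ 0\Big).
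\]

If $d\in\End(D)$ commutes with $t$, then $\Pi\circ d^{\oplus4}$ is a morphism. Let $\phi_j$ be the one for which $d$ is the projection onto $D_j$. Then $\phi_j\iota=c_j$.

Conversely, let $\psi$ be a morphism over $\kappa$. The conditions for $A_2,A_3,A_4$ give $\psi(0,0,w,w')=(0,dw,dw')$ for a unique $d\in\End(\bar D)$. The condition for $A_5$ says that $d$ commutes with $t$, so $d$ preserves each $\bar D_j$. The conditions for $A_1,A_6,A_7$ then force $\psi=\Pi\circ d^{\oplus4}$. The forms $\varepsilon_j(\psi)=\lambda_j(de_j)$ have the required properties.
\end{proof}

\section{Covariants, syzygies and Frobenius twists}\label{lower:section}
The idea behind the lower bound is that the derivative of a covariant is constrained twice. It commutes with the stabilizer of the point, and it is prescribed along the orbit. We let the stabilizer enforce the seven subspace conditions, and we let the tangent space of the orbit enforce the syzygy equation. The second constraint is absent for a finite group, whose orbits are discrete.

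\begin{Def}\label{datum}
Let $G$ be a group scheme over $\k$. A \emph{test datum} for $G$ consists of a faithfully flat homomorphism $\eta:G\to G'$, and of exact sequences
\[
0\to Q\to\tilde Q\to\k\to0,\qquad 0\to\k\to K_i\to L_i\to0\quad(1\le i\le7),
\]
the first of $G'$-modules and the others of $G$-modules, all free of finite rank over $\k$. With $H=\ker\bar\eta$, we require:
\begin{itemize}
\item[(a)] over $\kappa$, the first sequence does not split for the Lie algebra $\mathfrak g'$ of $\bar G'$;
\item[(b)] over $\kappa$, none of the other sequences splits for $H$;
\item[(c)] $\bar L_i^H=0$, $\End_H(\bar L_i)=\kappa$, and $\Hom_H(\bar L_i,\bar L_j)=0$ for $i\ne j$.
\end{itemize}
\end{Def}

\begin{Pro}\label{main}
Suppose that $G$ has a test datum. For every $m\ge1$ there is a $G$-module $V$, free over $\k$, with
\[
2\beta(G,V)>2^{2^m}.
\]
Its rank is $O(m)$ if $\kappa$ is infinite and $O(m\log2m)$ in general, the constants depending only on the ranks in the datum. It has a filtration whose quotients are among $\k$, $Q$, the $Q\ot L_i$, and their duals.
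\end{Pro}

\subsection{From systems to modules}
For a system $\bA$, let $\Phi(\bA)$ be the pushout of
\[
A\longleftarrow\bigoplus_iA_i\longrightarrow\bigoplus_iK_i\ot A_i ,
\]
where $G$ acts trivially on $A$ and the $A_i$. This defines a functor to $G$-modules, compatible with base change, and there is an exact sequence
\[
0\to A\to\Phi(\bA)\to\bigoplus_iL_i\ot A_i\to0 .
\]

\begin{Lem}\label{full}
For systems $\bA,\bB$ over $\kappa$ we have $\Phi(\bB)^H=B$, and every $H$-map $\psi:\Phi(\bA)\to\Phi(\bB)$ restricts to a morphism $\bA\to\bB$.
\end{Lem}

\begin{proof}
The first assertion follows from (c). So $\psi$ restricts to a map $\psi_0:A\to B$. Again by (c), the map induced on the quotients is $\bigoplus_i1\ot\psi_i$ for certain linear maps $\psi_i:A_i\to B_i$. Naturality of extension classes gives
\[
[\bar K_i]\ot\psi_0|_{A_i}=[\bar K_i]\ot\psi_i\quad\text{in}\quad \Ext^1_H(\bar L_i,\kappa)\ot\Hom(A_i,B).
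\]
By (b) the class $[\bar K_i]$ is not zero. Hence $\psi_0(A_i)=\psi_i(A_i)\subseteq B_i$.
\end{proof}

\subsection{The representation}
Take the data of Lemmas \ref{matrix} and \ref{systems}. Put $E=\Phi(\bA)$, $E'=\Phi(\bB)$ and $\mathcal H=\Hom_H(\bar E,\bar E')$. We write $\phi_j$ also for the $G$-map $\Phi(\phi_j):E\to E'$. By Lemma \ref{full} the $\varepsilon_j$ define linear forms on $\mathcal H$, and over $\kappa$
\begin{equation}\label{columns}
\psi(\iota x)=\sum_j\varepsilon_j(\psi)c_j(x)\qquad\text{for all }\psi\in\mathcal H .
\end{equation}

Choose $\tilde q\in\tilde Q$ above $1\in\k$. Then $\gamma(g')=g'\tilde q-\tilde q$ is a cocycle on $G'$ with values in $Q$. Let $G$ act on $Q$ through $\eta$. As $\iota(X)$ is fixed by $G$, the formula
\[
g(x,y)=\big(x,\ gy+\gamma(\eta g)\ot\iota x\big)
\]
defines a linear action of $G$ on $W=X\oplus(Q\ot E)$. Here and below, points take values in arbitrary algebras over the base. Put
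\[
M=Q\ot E',\qquad V=W^\#\oplus M .
\]
This $V$ has the rank and the filtration stated in Proposition \ref{main}.

Grade $R=S(V)^G=(\k[W]\ot S(M))^G$ by the degree in $M$. Then $R_0=\k[W]^G$, and $R_1$ is the module of equivariant polynomial maps $f:W\to M$.

\subsection{Differentiating a covariant}
For $f\in R_1$, let $\partial f$ be the derivative of $\bar f$ with respect to $y$, taken at $y=0$. It is a polynomial function of $x$ with values in $\Hom(\bar Q\ot\bar E,\bar Q\ot\bar E')$.

The group $H$ acts trivially on $\bar Q$, and $\gamma\circ\eta$ vanishes on it. So $\bar W=\bar X\oplus(\bar Q\ot\bar E)$ is a decomposition of $H$-modules, with trivial action on $\bar X$. Together with Lemma \ref{full} this gives
\begin{equation}\label{jet}
\bar f(x,0)\in\kappa[X]\ot\bar Q\ot\bar B,\qquad
\partial f\in\kappa[X]\ot\End(\bar Q)\ot\mathcal H .
\end{equation}

Let $\xi\in\Hom(\mathfrak g',\bar Q)$ be the map $Z\mapsto Z\tilde q$, that is, the derivative of $\gamma$ at the identity. By (a), it is not of the form $Z\mapsto Zq$ with $q\in\bar Q$. Choose a linear form $\theta$ on $\Hom(\mathfrak g',\bar Q)$ that vanishes on all maps of the latter form and has $\theta(\xi)=1$. Define a linear form $\tau$ on $\End(\bar Q)$ by $\tau(\alpha)=\theta(\alpha\circ\xi)$. Then $\tau(1)=1$. Put
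\[
\Psi(f)=\big((\tau\ot\varepsilon_j)\,\partial f\big)_{1\le j\le r}\ \in\ \kappa[X]^r .
\]

\begin{Lem}\label{image}
The image of $\Psi:R_1\to\kappa[X]^r$ is $\Syz_\kappa$.
\end{Lem}

\begin{proof}
Let $f\in R_1$. By \eqref{jet}, $G$ acts on $\bar f(x,0)$ through its action on $\bar Q$ alone. So equivariance at $(x,0)$ reads
\[
\bar f\big(x,\gamma(g')\ot\iota x\big)=(g'\ot1)\bar f(x,0)
\]
for $g'=\eta g$. As $\eta$ is faithfully flat, this holds for all points $g'$ of $\bar G'$. Taking points over the dual numbers, we get
\[
\partial f(x)\big(\xi(Z)\ot\iota x\big)=(Z\ot1)\bar f(x,0)\qquad\text{for }Z\in\mathfrak g'.
\]
View both sides as elements of $\kappa[X]\ot\Hom(\mathfrak g',\bar Q)\ot\bar E'$, and apply $\theta$. The right-hand side is sent to zero. The left-hand side is sent to $\big((\tau\ot1)\partial f(x)\big)(\iota x)$, which equals $\sum_j\Psi(f)_j\,c_j(x)$ by \eqref{columns}. Thus $\Psi(f)\in\Syz_\kappa$.

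Conversely, lift a given element of $\Syz_\kappa$ to $a\in\Syz_\k$, and put
\[
f_a(x,y)=\sum_ja_j(x)\,(1\ot\phi_j)(y).
\]
Since $\phi_j\iota=c_j$, we have
\[
f_a\big(g(x,y)\big)=gf_a(x,y)+\gamma(\eta g)\ot\sum_ja_j(x)c_j(x)=gf_a(x,y).
\]
So $f_a\in R_1$. Finally $\Psi(f_a)=\bar a$, because $\tau(1)=1$ and $\varepsilon_j(\bar\phi_i)=\delta_{ij}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
Suppose that $R$ is generated in total degrees at most $\beta$. We may take the generators homogeneous for the degree in $M$. Then $R_1$ is spanned by products $u_1\cdots u_lf$, where the $u_i\in R_0$ and $f\in R_1$ are generators.

For $u\in R_0$ write $u^0=\bar u(x,0)\in\kappa[X]$. The Leibniz rule for $\partial$ gives
\[
\Psi(uvf)=u^0\,\Psi(vf)+v^0\,\Psi(uf)-u^0v^0\,\Psi(f)
\]
for all $u,v\in R_0$ and $f\in R_1$. By Lemma \ref{image} and induction on $l$, the $\kappa[X]$-module $\Syz_\kappa$ is therefore generated by the $\Psi(f)$ and $\Psi(uf)$, with $u$ and $f$ among the generators. These vectors have entries of degree less than $2\beta$. Lemma \ref{matrix} now gives $2\beta>2^{2^m}$.
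\end{proof}

\subsection{Test data in characteristic $p$}
Let $G$ be a Chevalley group scheme over $\F_p$ that is not a torus. Let $\mathrm{Fr}:G\to G$ be the Frobenius homomorphism, and $G_N$ the kernel of $\mathrm{Fr}^N$. We write $Y^{(i)}$ for the pullback of a module $Y$ along $\mathrm{Fr}^i$.

\begin{Lem}\label{extension}
There is an exact sequence of $G$-modules $0\to\F_p\to K\to L\to0$, with $L$ simple and nontrivial, that does not split for $\Lie G$.
\end{Lem}

\begin{proof}
By Nagata's theorem \cite{N}, $G$ is not linearly reductive. So $\Ext^1_G(L,\F_p)\ne0$ for some simple module $L$. This $L$ is nontrivial, because $G$ has no nonzero homomorphism to $\G_a$. Choose a nonsplit extension $K$ for which the highest weight of $L$ has minimal length.

Invariants for $\Lie G$ are the same as invariants for $G_1$. Suppose that $K$ splits for $G_1$. The submodule $\Hom_{G_1}(L,\F_p)$ of the simple module $L^\#$ is zero or all of $L^\#$. If it is zero, restriction is an isomorphism of $G$-modules $\Hom_{G_1}(K,\F_p)\to\F_p$. Then $K$ splits for $G$, which is absurd. Otherwise $G_1$ acts trivially on $L$, hence on $K$. Then $K$ is the Frobenius twist of a nonsplit extension of the same kind with a shorter highest weight. This contradicts our choice.
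\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}(1)]
With $K$ and $L$ as in Lemma \ref{extension}, put
\[
\tilde Q=K^\#,\quad Q=L^\#,\qquad K_i=K^{(i)},\quad L_i=L^{(i)}\quad(1\le i\le7).
\]
The $L_i$ are absolutely simple, nontrivial and pairwise nonisomorphic. The $K_i$ do not split for $G$, as $\mathrm{Fr}$ is faithfully flat. In a given finite dimensional module, the invariants of $G_N$ equal those of $G$ when $N$ is large \cite[I.9.8]{J}. Choose $N$ so that this holds for the finitely many modules $L_i$, $\Hom(L_i,L_j)$ and $K_i^\#$.

Take $G'=G$ and $\eta=\mathrm{Fr}^N$, so that $H=G_N$, and extend scalars to $\k$. Conditions (a), (b) and (c) hold, so we have a test datum. The weights of the modules in Proposition \ref{main} lie in a finite set which depends only on $G$ and $p$. Given $n$, take $m$ as large as the rank estimate allows, and add a trivial module to reach dimension $n$. This does not decrease $\beta$, and the lower bounds follow.

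For $N'>N$, the homomorphism $\mathrm{Fr}^N:G_{N'}\to G_{N'-N}$ is faithfully flat with kernel $G_N$, and its target has Lie algebra $\Lie G$. So the datum restricts to a test datum for $G_{N'}$, which produces the same modules $V$.
\end{proof}

\subsection{A test datum over the integers}
Over $\Z$ we replace Frobenius twists by the factors of a product.

\begin{proof}[Proof of Theorem \ref{lower}(2)]
Take $\kappa=\F_2$. Let $\SL_2$ act by conjugation on the module $K$ of integral $2\times2$ matrices, with its basis $e_{ij}$. Let $L$ be the quotient of $K$ by the scalar matrices.

Over $\F_2$ the identity matrix equals $[e_{12},e_{21}]$. It is thus killed by every linear form on $\bar K$ that is invariant under the Lie algebra. So $0\to\F_2\to\bar K\to\bar L\to0$ splits neither for the Lie algebra nor for the group.

The zero weight space of $\bar L$ is spanned by $e_{11}$. The two root subgroups send this vector to $e_{11}+te_{12}$ and to $e_{11}+te_{21}$. So it is not invariant, and it generates $\bar L$. Hence $\bar L$ has no nonzero invariants and only scalar endomorphisms.

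Let $G=(\SL_2)^8$ and let $\eta$ be the last projection. Take $\tilde Q=K^\#$ and $Q=L^\#$ for the last factor. For $i\le7$, let $K_i$ and $L_i$ be $K$ and $L$ with the action of the $i$-th factor. If $i\ne j$, the $j$-th factor acts trivially on $\bar L_i$ and has no nonzero invariants in $\bar L_j$, so $\Hom_H(\bar L_i,\bar L_j)=0$. We have a test datum, and we conclude from Proposition \ref{main} as before.
\end{proof}

\begin{Rem}
For these lattices $V$, the modules $V\ot\Q$ are sums of copies of finitely many fixed simple modules. By Weyl's polarization theorem, the algebras $S(V)^G\ot\Q$ are generated in degrees bounded independently of the rank. The large generators are needed only to remove denominators.
\end{Rem}

\begin{Rem}
Bunnett \cite{Bu} has shown that linear actions of $\G_a$ have finitely generated invariants in every characteristic. Let $\G_a$ be the positive root subgroup of $\SL_2$, and let $V$ be an $\SL_2$-module. The weights of $S(V)^{\G_a}$ are nonnegative, and its weight zero part is $S(V)^{\SL_2}$. So the latter algebra is a graded quotient of the former, and $\beta(\G_a,V)\ge\beta(\SL_2,V)$. The lower bounds of Theorem \ref{lower}(1) therefore hold for $\G_a$ as well.
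\end{Rem}

Two questions are left open by our methods.

\begin{Pb}
For fixed large $h$, does $\beta_\Z(\SL_2;n,h)$ grow doubly exponentially with $n$?
\end{Pb}

\begin{Pb}
Over a field, the cohomology algebra $\mathrm H^*(G,S(V))$ is finitely generated \cite{TvdK}. Do the degrees of its generators satisfy a bound of the shape given in Theorem \ref{upper}?
\end{Pb}

\end{document}
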